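\documentclass{amsart}
\usepackage{amssymb,amsthm,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\J}{\mathcal J}
\newcommand{\T}{\mathcal T}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\bb}{\mathbf b}
\newcommand{\bk}{\mathbf k}
\newcommand{\bd}{\mathbf d}
\newcommand{\bn}{\mathbf n}
\newcommand{\ex}{\mathbf e}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[A thin free boundary problem for the Lam\'e system]{A thin free boundary problem for the Lam\'e system: regularity of planar crack fronts}
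\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the vectorial thin one-phase problem which governs a brittle crack confined to a plane in a three-dimensional isotropic elastic body. The components are coupled through the equation, and neither a maximum principle nor a monotonicity formula is available. For every Poisson ratio in $(-1,1/2)$ and every mixture of the three fracture modes, we prove that flat fronts of energy minimizers are $C^{1,\alpha}$. The whole front is $C^{1,\alpha}$ if the Poisson ratio is small, or if the crack is close to pure opening. The main tool is a calibration of straight fronts, obtained by slicing the energy along lines.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the energy of a brittle body which can break only along a given plane. Let $B_1\subset\R^3$ be the unit ball, let $\B_1=B_1\cap\{y=0\}$, and let $\nu\in(-1,1/2)$ be the Poisson ratio. For a displacement $w\in H^1(B_1\setminus \B_1;\R^3)$, with strain $e(w)$ and jump $[w]$ across $\B_1$, the Griffith energy \cite{FM} is
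\be\label{G}
\mathcal G(w)=\int_{B_1\setminus\B_1}\Big(2|e(w)|^2+\frac{2\nu}{1-2\nu}(\dv w)^2\Big)\,\mathrm dX+\frac\pi8\,\mathcal L_2(\{[w]\neq0\}).
\ee
The shear modulus and the toughness have been normalized by scaling. We call $w$ a \emph{local minimizer} if $\mathcal G(w)\le\mathcal G(w+\psi)$ for all $\psi\in H^1(B_1\setminus\B_1;\R^3)$ with compact support in $B_1$. Minimizers with given boundary values exist by the direct method. The \emph{crack} is $\Omega(w)=\{[w]\ne0\}\subset\B_1$ and the \emph{front} is $F(w)=\B_1\cap\p\Omega(w)$.

The front is a thin free boundary. Set $\lambda=1/(1-\nu)\in(1/2,2)$ and $g=([w^1],[w^2],\sqrt\lambda\,[w^3])$. In the whole space, minimizing $2\mathcal G$ for a given jump leaves the nonlocal Bernoulli energy
\be\label{M}
\int_{\R^2}\hat g^*M(\xi)\hat g\,\mathrm d\xi+\frac\pi4\mathcal L_2(\{g\ne0\}),\qquad M(\xi)=|\xi|I+(\lambda-1)\frac{\xi\otimes\xi}{|\xi|},
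\ee
where $\xi=(\xi_1,\xi_2,0)$. This classical formula follows by splitting each Fourier mode into an antiplane shear and a plane strain problem.

For pure opening, that is $g^1=g^2=0$, \eqref{M} is the scalar problem introduced by Caffarelli, Roquejoffre and Sire \cite{CRS}. De Silva and Roquejoffre \cite{DR} proved that its flat free boundaries are $C^{1,\alpha}$, and De Silva and Savin \cite{DS} proved that minimizers have no singular points when the thin space is a plane. Ros-Oton and Weidner \cite{RW} treated general scalar kernels. For $\nu=0$, \eqref{M} is the vectorial problem of De Silva and Tortone \cite{DT}. There the components are harmonic and interact only through the measure term. The Weiss formula shows that blow-ups are scalar, and barriers reduce flat solutions to the scalar theory.

When $\nu\ne0$ and the crack is sheared, the components are coupled by the equation and these tools are lost. This is the usual situation in mixed-mode fracture, where the front is assumed to be smooth and is studied by the perturbation formulas of Rice \cite{Rice} and Gao and Rice \cite{GR}; see \cite{ESSPL} for the variational setting. We know of no regularity theorem for the front in this case. For Bernoulli problems governed by systems and with a free boundary of codimension one, the optimal regularity of the solution was obtained only recently by De Philippis, Hirsch and Nahon \cite{DHN}. The Signorini problem for the Lam\'e system reduces to a scalar one \cite{RS}, and the cohesive model of \cite{CCF} is scalar. The results of \cite{BIL,FLS,LL,LLN} on unconstrained Griffith minimizers concern two-dimensional bodies or the crack surface away from its front.

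\subsection{Main results and organization of the paper.}
Let $\mathrm{Reg}(F(w))$ be the set of points of $F(w)$ near which the front is a curve of class $C^{1,\alpha}$ for every $\alpha<1$, with the crack on one side of it. Let $\mathrm{Sing}(F(w))$ be the rest of the front.

\begin{thm}\label{main}
Let $w$ be a local minimizer of \eqref{G} with $\|w\|_{H^1}\le\Lambda$. Then $[w]\in C^{0,1/2}_{\rm loc}(\B_1)$. Moreover:
\begin{enumerate}
\item[1.] There is an absolute constant $\nu_0>0$ such that $\mathrm{Sing}(F(w))$ is empty whenever $|\nu|\le\nu_0$.
\item[2.] For every $\nu\in(-1,1/2)$ there is $\bar\eps=\bar\eps(\nu,\Lambda)>0$ such that $\mathrm{Sing}(F(w))\cap\B_{1/2}$ is empty whenever $|[w^1]|+|[w^2]|\le\bar\eps$ in $\B_1$.
\end{enumerate}
\end{thm}

Both statements rest on the following theorem, in which neither the coupling nor the shear is small.

\begin{thm}\label{flat}
For every $\nu\in(-1,1/2)$ and $\Lambda>0$ there is $\bar\eps>0$ with the following property. If $w$ is a local minimizer of \eqref{G} with $\|w\|_{H^1}\le\Lambda$ and
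\[
\B_1\cap\{x_2>\bar\eps\}\subset\Omega(w)\subset\{x_2>-\bar\eps\},
\]
then $F(w)\cap\B_{1/2}\subset\mathrm{Reg}(F(w))$.
\end{thm}

The key observation is that $M$ is an average of one-dimensional half-Laplacians with matrix weights, and that these weights are positive definite exactly for $-1<\nu<1/2$. The restriction of a straight-front solution to each line minimizes the corresponding one-dimensional energy. Hence straight fronts are strict minimizers, for any mixture of modes. Cutting and pasting at well-chosen points of the front turns this fact into a Caccioppoli inequality, which takes the place of the Harnack inequality in \cite{DR,DT}.

The one-dimensional calibration is the classical field of extremals; see \cite{CEF} for nonlocal fields. The passage from a Caccioppoli inequality to excess decay follows the scheme of De Giorgi and Allard \cite{All}, combined with a blow-up over scales as in \cite{Si}. The symbol of the linearized problem is the one found in \cite{GR}.

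\begin{rem}
We do not know whether $\mathrm{Sing}(F(w))$ is empty for all $\nu$ and all loads, and $\nu_0$ comes from a compactness argument. As in \cite{BIL,FLS,LL}, we impose no non-interpenetration constraint. The critical dimension of the scalar problem is not addressed here.
\end{rem}

In Section \ref{local} we replace \eqref{G} by a simpler functional and prove optimal regularity and non-degeneracy. Section \ref{calib} contains the calibration and Section \ref{cacc} the Caccioppoli inequality. In Section \ref{linear} we prove a Liouville theorem for the linearized problem. In Section \ref{final} we obtain the improvement of flatness and the main theorems.

\subsection{Notation.}
We write $X=(x,y)=(x_1,t,y)$, so that $t=x_2$, and we set $z=(t,y)$, $r=|z|$. Further, $B_\rho^+=B_\rho\cap\{y>0\}$, $\B_\rho=B_\rho\cap\{y=0\}$, and
\[
Z_\rho=\{|x_1|<\rho,\ r<\rho,\ y>0\},\qquad P=\{t\le0,\ y=0\},\qquad L=\{r=0\}.
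\]
We denote by $U(t,y)$ the real part of $\sqrt{t+iy}$. For $G$ with values in $\R^3$ and trace $g$ on $\{y=0\}$ we put $\Omega(G)=\{g\neq0\}$ and $F(G)=\p\Omega(G)$. We abbreviate the first term of \eqref{M} by $\langle Mg,g\rangle$. Constants depend only on the bound $\Lambda$ in Definition \ref{class} and on a compact subinterval of $(1/2,2)$ containing $\lambda$, unless other parameters are indicated.

\section{Local behavior of solutions}\label{local}

\subsection{The extended functional}
For $G\colon B_1^+\to\R^3$ let
\[
\J(G)=\int_{B_1^+}Q(\nabla G)\,\mathrm dX+\frac\pi4\mathcal L_2(\Omega(G)),
\]
\begin{multline*}
Q(\nabla G)=|\p_yG|^2+|\nabla_xG^3|^2+\lambda^2(\p_1G^1+\p_tG^2)^2\\
+(\p_1G^2-\p_tG^1)^2-\tfrac12\det\nabla_x(G^1,G^2).
\end{multline*}
The determinant is a null Lagrangian, and it makes $Q$ positive definite. We also write $Q$ for the associated bilinear form. Local minimizers of $\J$ are free on $\{y=0\}$. They solve
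\[
\mathcal LG:=\Delta G+(\lambda^2-1)\nabla_x(\p_1G^1+\p_tG^2)=0\quad\text{in }\{y>0\},
\]
and the conormal derivative is $\p_yG$. The decaying solution with trace $h$ is $\Ext h$, with Fourier transform $e^{-yM(\xi)}\hat h$. Thus any $\Phi\in H^1$ with bounded support and trace $h$ satisfies
\be\label{orth}
\int Q(\nabla\Phi)=\langle Mh,h\rangle+\int Q(\nabla(\Phi-\Ext h)).
\ee
Local minimality is preserved by the rescalings $\rho^{-1/2}G(x_0+\rho x,\rho y)$, and by rotations acting at the same time on $x$ and on $(G^1,G^2)$.

\begin{prop}\label{red}
Let $w$ be a local minimizer of \eqref{G} and $x_0\in\B_{1/2}$. For some $\rho_0=\rho_0(\nu)>0$ there is a local minimizer $G$ of $\J$ in $B_{\rho_0}^+(x_0)$ with trace $g=([w^1],[w^2],\sqrt\lambda[w^3])$ and $\|G\|_{H^1}\le C\|w\|_{H^1}$.
\end{prop}
\begin{proof}
After a translation and a dilation we may take $x_0=0$. Let $\mathcal E$ be twice the bilinear form of the elastic energy. For $h\in H^{1/2}$ with compact support, let $\mathcal Kh$ be the displacement of least energy in the whole space with jump $(h^1,h^2,\lambda^{-1/2}h^3)$. If $\psi$ has this jump, then $\mathcal E(\mathcal Kh',\psi)=\langle Mh',h\rangle$ for every $h'$. The kernel of $\mathcal K$ consists of derivatives of the Kelvin matrix, so it is analytic away from the origin.

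Let $g_0$ be a cutoff of $g$ which equals $g$ on $\B_{3/4}$. Then $w-\mathcal Kg_0$ solves the Lam\'e system in all of $B_{3/4}$. Hence $\mathcal E(w-\mathcal Kg_0,\psi)=\int f\cdot h$ for $\psi$ supported in $B_{3/4}$, with $f$ analytic. For $h$ supported in $\B_{1/4}$, test the minimality of $w$ with a cutoff of $\mathcal Kh$. This gives
\be\label{wmin}
2\langle Mg_0,h\rangle+2\int f\cdot h+\langle Mh,h\rangle+CN^2+\frac\pi4\int(\chi_{\{g+h\ne0\}}-\chi_{\{g\ne0\}})\ge0,
\ee
where $N$ is the $C^1$ norm of $\mathcal Kh$ in $B_{3/4}\setminus B_{1/2}$.

By the Cauchy--Kovalevskaya theorem, in a fixed ball there is $\Theta_f$ with $\mathcal L\Theta_f=0$, and with $\Theta_f=0$, $\p_y\Theta_f=-f$ on $\{y=0\}$. Set $G=\Ext g_0+\Theta_f$. Let $\Phi$ be supported in $B_\rho$ with trace $h$, and put $V=\Ext h$ and $D^2=\int_{|X|>\rho}|\nabla V|^2$. Subtracting \eqref{wmin} and using \eqref{orth}, we get
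\[
\J(G+\Phi)-\J(G)\ge cD^2-CN^2.
\]
Each value of $\mathcal Kh$ or $\nabla \mathcal Kh$ in the annulus has the form $\int f'\cdot h$, with $f'$ uniformly analytic. Let $\eta$ be a cutoff between $B_\rho$ and $B_{2\rho}$. Since $\eta\Theta_{f'}$ has zero trace,
\[
\int f'\cdot h=\int Q(\nabla\Theta_{f'},\nabla(\eta V))-Q(\nabla(\eta\Theta_{f'}),\nabla V).
\]
The integrand vanishes in $B_\rho$ and is at most $C(\rho^{-1}|V|+|\nabla V|)$ in $B_{2\rho}$. Hardy's inequality outside $B_\rho$ yields $N\le C\rho^{3/2}D$. So $G$ is a minimizer in $B_\rho^+$ for $\rho$ small.
\end{proof}

From now on we work with $\J$.

\subsection{Optimal regularity}
The argument of \cite{CRS} uses no comparison principle.

\begin{prop}\label{opt}
Let $G$ be a local minimizer in $B_1^+$. For $X\in B_{1/2}^+$ and $\rho<1/4$,
\[
\int_{B_\rho(X)\cap B_1^+}|\nabla G|^2\le C\rho^2\Big(1+\rho^{1/2}\int_{B_1^+}|\nabla G|^2\Big),
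\]
with $C$ independent of $G$. In particular $G$ is locally $C^{0,1/2}$ up to $\{y=0\}$.
\end{prop}
\begin{proof}
Let $\phi(\rho)$ be the Dirichlet energy in a half ball centered on $\{y=0\}$. Replace $G$ there by the solution of $\mathcal LV=0$ with $\p_yV=0$ on the flat part. Minimality gives $\int|\nabla(G-V)|^2\le C\rho^2$. The even reflection of $V$ solves the system, so $\phi(s)\le C(s/\rho)^3\phi(\rho)+C\rho^2$ for $s<\rho$. Campanato's iteration gives the bound for these balls, and interior estimates give it for the others.
\end{proof}

\begin{defn}\label{class}
We write $G\in\M(B_R)$ if $G$ is a local minimizer in $B_R^+$ and $\int_{B_\rho(X)\cap B_R^+}|\nabla G|^2\le\Lambda\rho^2$ for all balls.
\end{defn}

This class is invariant under rescaling. By Proposition \ref{opt}, all sufficiently small rescalings of a minimizer belong to it, with $\Lambda$ independent of the minimizer.

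\subsection{Non-degeneracy}

\begin{prop}\label{nondeg}
If $G\in\M(B_1)$ and $0\in\overline{\Omega(G)}$, then $\sup_{\B_\rho}|g|\ge c\rho^{1/2}$ for $\rho\le1/2$.
\end{prop}
\begin{proof}
Let $a(\rho)=\rho^{-2}\mathcal L_2(\Omega(G)\cap\B_\rho)$ and $m(\rho)=\rho^{-1/2}\sup_{\B_\rho}|g|$. We claim that
\be\label{am}
a(1/2)\le Cm(1)a(1)\qquad\text{if }m(1)\le1.
\ee
Let $V$ be the extension of a cutoff of $g$ which equals $g$ on $\B_{3/4}$. Then $G-V$ is a solution with zero trace on $\B_{3/4}$, so its gradient is bounded in $B_{2/3}^+$. Compare $G$ with $G-\eta V$, where $\eta$ is a cutoff between $B_{1/2}$ and $B_{2/3}$ with $|\nabla\eta|^2\le C\eta$. We get
\[
c\,a(1/2)\le C\int_{\B_1}|g|+\int Q(\nabla((1-\eta)V))-Q(\nabla V)\le C\int_{\B_1}|g|+C\int_{B_1^+}|V|^2.
\]
Since $\|V\|_{L^2(B_1^+)}\le C\|g\|_{L^2(\B_1)}$, the claim follows.

H\"older continuity gives $m(1/2)\le Ca(1)^{1/4}$ when $a(1)$ is small. Hence, by the rescaled form of \eqref{am}, there is $a_0>0$ such that $a(\rho)\le a_0$ implies $a(\rho/4)\le a(\rho)/2$. In that case the density of $\Omega(G)$ at the center is zero. As $\Omega(G)$ is open, $a(\rho)\ge a_0$ at all its points, and so at all points of its closure. Now \eqref{am} gives $m(\rho)\ge c$.
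\end{proof}

\begin{lem}\label{compact}
Let $G_k\in\M(B_1)$, with parameters $\lambda_k\to\lambda$, and let $0\in F(G_k)$. A subsequence converges locally uniformly to some $G\in\M(B_1)$ with $0\in F(G)$.
\end{lem}
\begin{proof}
Convergence follows from the H\"older bound, and $0\in F(G)$ follows from Proposition \ref{nondeg}. Both terms of $\J$ are lower semicontinuous. Given a competitor $G'$ for $G$, test $G_k$ with $\eta G'+(1-\eta)G_k$. Here $\eta$ falls from $1$ to $0$ in one of $n$ disjoint shells outside the support of $G'-G$. For a suitable shell the error is at most $C/n+o(1)$ as $k\to\infty$. Hence $\J(G)\le\J(G')$.
\end{proof}

We now introduce the solutions with a straight front. For $\bb\in\R^3$ let
\[
\bU_\bb=\big(b_1U(t,y),\ \lambda^{-1/2}b_2U(t,\lambda y),\ b_3U(t,y)\big).
\]
It solves the \emph{mixed problem}
\be\label{mixed}
\mathcal LW=0\ \text{ in }\{y>0\},\qquad W=0\ \text{ on }P\setminus L,\qquad\p_yW=0\ \text{ on }\{t>0,\ y=0\}.
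\ee
A \emph{flat solution} is the image of some $\bU_\bb$ with $|\bb|=1$ under a rigid motion of the plane. The numbers $b_3,b_2,b_1$ are, up to constants, the stress intensity factors of modes I, II, III.

Below, $\bU=\bU_\bb$ with $|\bb|=1$, and $\bU^c=\bU(t-c,y)$. The trace of $\bU$ is $\bk\sqrt{t_+}$, where $\bk=(b_1,\lambda^{-1/2}b_2,b_3)$. With $M_0=M(0,1)$ we have $\bk\cdot M_0\bk=1$, and $\p_y\bU=\frac12|t|^{-1/2}M_0\bk$ on $P$.

\begin{lem}\label{away}
Let $\tau>0$, $G\in\M(B_1)$ and $\eps=\|G-\bU\|_{L^2(B_1^+)}\le\eps_\tau$. In $B_{3/4}\cap\{r>\tau\}$ we have $\Omega(G)=\{t>0\}$ and $|G-\bU|+|\nabla(G-\bU)|\le C_\tau\eps$.
\end{lem}
\begin{proof}
By interpolation, $|G-\bU|\le C\eps^{1/4}$ in $B_{7/8}^+$. With Proposition \ref{nondeg}, this identifies $\Omega(G)$ in $\{r>\tau/2\}$. There $G-\bU$ solves \eqref{mixed}, and linear estimates apply.
\end{proof}

\section{A calibration for flat solutions}\label{calib}

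For $u\in\R$ and $y>0$ set
\[
\Xi(u,y)=\frac{(2u^3,\,uy)}{4u^4+y^2},\qquad A(u,y)=\Big(\frac14\log\Big(1+\frac{4u^4}{y^2}\Big),\ \frac12\arctan\frac{2u^2}y\Big).
\]
All translates of $U$ satisfy $\nabla_zU=\Xi(U,y)$. For any function $u$, differentiation gives
\be\label{null}
\dv_z A(u,y)=2\,\Xi(u,y)\cdot\nabla_zu-|\Xi(u,y)|^2.
\ee

\begin{lem}\label{1d}
If $u-U\in H^1(\R^2_+)$ has bounded support, then
\[
\int_{\R^2_+}\big(|\nabla u|^2-|\nabla U|^2\big)+\frac\pi4\int_\R\big(\chi_{\{u(\cdot,0)\ne0\}}-\chi_{\{t>0\}}\big)=\int_{\R^2_+}|\nabla u-\Xi(u,y)|^2.
\]
\end{lem}
\begin{proof}
Subtract the identities \eqref{null} for $u$ and $U$, and integrate over $\{y>\delta\}$. As $\delta\to0$, the second component of $A(u(t,\delta),\delta)$ tends to $\pi/4$ at almost every $t$ with $u(t,0)\neq0$. It tends to $0$ at almost every other $t$, because there $u(t,\delta)^2\le\delta\int_0^\delta u_y^2=o(\delta)$.
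\end{proof}

To treat the three components alike, we associate with $G$ the functions
\[
\tilde G=\big(G^1,\ \sqrt\lambda\,G^2(x,y/\lambda),\ G^3\big),\qquad u=\bb\cdot\tilde G,\qquad v=\tilde G-u\,\bb.
\]
Then $\tilde\bU=U\bb$. The \emph{excess density} of $G$ is
\[
\ex(G)=|\p_1u|^2+|\nabla_zu-\Xi(u,y)|^2+|\nabla v|^2.
\]
It vanishes for all the translates $\bU^c$.

\begin{prop}\label{strict}
If $G-\bU\in H^1(\R^3_+)$ has bounded support, then
\[
\int_{\R^3_+}\ex(G)\le C\big(\J(G)-\J(\bU)\big).
\]
\end{prop}
\begin{proof}
{\it Step 1 - One line.} Let $h\in H^{1/2}(\R)$ have compact support. Minimizing over the extensions of $h$ in Lemma \ref{1d}, we get
\[
\int|\xi||\hat h|^2-\int_{t<0}\frac{h}{|t|^{1/2}}+\frac\pi4\int\big(\chi_{\{\sqrt{t_+}+h\ne0\}}-\chi_{\{t>0\}}\big)\ge0.
\]
Now let $h$ be vector valued, let $B$ be a positive definite matrix and let $\bk'\ne0$. Apply this inequality to $h\cdot B\bk'/(\bk'\cdot B\bk')$. By Cauchy--Schwarz,
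\be\label{line}
\int|\xi|\,\hat h^*B\hat h-\int_{t<0}\frac{h\cdot B\bk'}{|t|^{1/2}}+\frac\pi4\,\bk'\cdot B\bk'\int\big(\chi_{\{\bk'\sqrt{t_+}+h\ne0\}}-\chi_{\{t>0\}}\big)\ge0.
\ee

{\it Step 2 - All lines.} Let $\omega$ range over the half circle $\{|\omega|=1,\ \omega_2>0\}$. As $2\times2$ matrices,
\[
\frac12\int|\xi\cdot\omega|\,\mathrm d\omega\;I=|\xi|I,\qquad\frac12\int|\xi\cdot\omega|\,(3\omega\otimes\omega-I)\,\mathrm d\omega=\frac{\xi\otimes\xi}{|\xi|}.
\]
Therefore
\be\label{crofton}
M(\xi)-c\,\frac{\xi_1^2}{|\xi|}I=\frac12\int|\xi\cdot\omega|B(\omega)\,\mathrm d\omega,
\ee
where
\[
B(\omega)=\begin{pmatrix}(2-\lambda)I+3(\lambda-1)\omega\otimes\omega&0\\0&1\end{pmatrix}-c\,(3\omega_1^2-1)I.
\]
The first matrix has eigenvalues $2-\lambda$, $2\lambda-1$ and $1$. So $B(\omega)$ is positive definite for a small $c>0$.

Let $\Phi=G-\bU$, with trace $h$. On a line of direction $\omega$, the trace of $\bU$ is $\bk'\sqrt{s_+}$, where $s$ is the arc length and $\bk'=\sqrt{\omega_2}\,\bk$. We integrate \eqref{line}, with $B=B(\omega)$, over all these lines and then over $\omega$. By \eqref{crofton} at $\xi=(0,1)$ we have $\frac12\int\omega_2B(\omega)\,\mathrm d\omega=M_0$. Hence
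\[
\langle Mh,h\rangle-\int_P\frac{h\cdot M_0\bk}{|t|^{1/2}}+\frac\pi4\int\big(\chi_{\Omega(G)}-\chi_{\{t>0\}}\big)\ge c\int\frac{\xi_1^2}{|\xi|}|\hat h|^2.
\]
By \eqref{orth}, the left-hand side equals $\J(G)-\J(\bU)-\int Q(\nabla(\Phi-\Ext h))$. The right-hand side controls $\int|\p_1\Ext h|^2$. It follows that
\be\label{tilt}
\int|\p_1G|^2\le C\big(\J(G)-\J(\bU)\big).
\ee

{\it Step 3 - The normal derivatives.} Write $\J(G)-\J(\bU)=I_0+I_1+I_2$, where $I_j$ collects the terms of degree $j$ in $\p_1G$ and $I_0$ includes the measure term. The inequality \eqref{tilt} for $G(2x_1,z)$ gives $\frac12I_0+I_1+2I_2\ge0$. Thus
\[
I_0\le2\big(\J(G)-\J(\bU)\big)+2I_2\le C\big(\J(G)-\J(\bU)\big).
\]
The part of $\int Q(\nabla G)$ of degree zero is $\int|\nabla_z\tilde G|^2=\int|\nabla_zu|^2+|\nabla_zv|^2$, and $\Omega(u)\subset\Omega(G)$. Lemma \ref{1d} on each plane $\{x_1=a\}$ then gives $I_0\ge\int|\nabla_zu-\Xi(u,y)|^2+|\nabla_zv|^2$.
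\end{proof}

\begin{rem}\label{norm}
In particular, flat solutions are minimizers. Conversely, if $\bU_\bd\ne0$ is a minimizer, then $|\bd|=1$. Indeed, $\bU_\bd$ also minimizes the functional in which $\pi/4$ is replaced by $|\bd|^2\pi/4$. If $|\bd|\neq1$, subtracting the first inner variations would show that the area of $\{t>0\}$ is stationary, which is false.
\end{rem}

\section{Flat free boundaries: the Caccioppoli inequality}\label{cacc}

\subsection{Key lemmas}
We begin with a bound which involves no smallness.

\begin{lem}\label{rough}
If $G\in\M(B_{8s})$, then $\int_{B_s^+}\ex(G)\le Cs^2$. In the setting of Lemma \ref{away}, $\ex(G)\le C_\tau\eps^2$ in $B_{1/3}^+\cap\{r>2\tau\}$.
\end{lem}
\begin{proof}
For the first claim, take $s=1$; we must bound $\int|\Xi(u,y)|^2$. If $|u|\ge1$ in $B_2^+$, then $|\Xi|\le1$. Otherwise $|u|\le C$ in $B_2^+$, so $A(u,y)$ is integrable and its second component is bounded. We then multiply \eqref{null} by the square of a cutoff, integrate over $\{y>\delta\}$, absorb the term $\Xi\cdot\nabla_zu$ and let $\delta\to0$.

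For the second claim, note that $u-U$ vanishes on $P$, and that $U\ge c\,\mathrm{dist}(\cdot,P)$ in bounded sets. Hence
\be\label{ratio}
|u/U-1|\le C_\tau\eps
\ee
in the given region. We conclude by $|u\,\p_u\Xi|\le C|\Xi|$.
\end{proof}

The next lemma shows that the excess controls the distance to a translate of $\bU$ away from the front.

\begin{lem}\label{step}
There are $\delta_0,\delta_1>0$ with the following property. Let $G\in\M(B_1)$, $\|G-\bU\|_{L^2(B_1^+)}\le\delta_0$ and $E=\int_{B_{1/2}^+}\ex(G)$. Then there is $c$, with $|c|\le C\delta_0$, such that
\[
\Omega(G)=\{t>c\},\qquad|G-\bU^c|+|\nabla(G-\bU^c)|\le C\sqrt E
\]
in the shell $S=\{|x_1|<\frac1{10},\ \frac1{100}<|z-(c,0)|<\frac1{10},\ y\ge0\}$. If $E\le\delta_1$, then also $\|G-\bU^c\|_{L^2(B_{1/2}^+(0,c,0))}\le\delta_0/4$.
\end{lem}
\begin{proof}
Let $D=B_{1/3}^+\cap\{r>1/400\}$. By \eqref{ratio}, $u>0$ in $D$. So $u=U(T,y)$, where $T=u^2-y^2/(4u^2)$ satisfies $|T-t|\le C\delta_0$. We have
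\[
\nabla u-(0,\Xi(u,y))=U_t(T,y)\nabla(T-t),\qquad U_t(T,y)\ge cy .
\]
Hence $\int_Dy^2|\nabla(T-t)|^2\le CE$. On a bounded Lipschitz domain, the $L^2$ distance of a function $f$ from its mean is at most $C\|\mathrm{dist}(\cdot,\p D)\nabla f\|_{L^2}$, see \cite{BS}. Thus $\int_D|u-U(t-c,y)|^2\le CE$, with $-c$ the mean of $T-t$. Since $v=0$ on $P\cap\overline D$, also $\int_D|v|^2\le CE$. This bounds $G-\bU^c$ in $L^2$ of a neighborhood of $S$. There it solves \eqref{mixed}, by Lemma \ref{away}, and the first claim follows.

For the second, keep $\delta_0$ fixed and consider a sequence with $E\to0$. A subsequence converges locally uniformly. The limit equals some $\bU^c$ in $S$, and hence in $B_1^+$ by analyticity.
\end{proof}

Now let $G\in\M(B_{100})$ and $\eps=\|G-\bU\|_{L^2(B_{100}^+)}\le\delta_0$. For $|a|\le3$ set
\[
s_j=2^{-j},\qquad E_j=\int_{Z_4\cap\{|x_1-a|<s_j\}}\ex(G).
\]

\begin{lem}\label{descent}
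Assume that $E_j\le\delta_1s_j^2$ for $0\le j\le N$. Then there are $c_0,\dots,c_N$ such that
\be\label{shell}
\Omega(G)=\{t>c_j\},\qquad|G-\bU^{c_j}|+s_j|\nabla(G-\bU^{c_j})|\le C\sqrt{E_j/s_j}
\ee
in $S_j=\{|x_1-a|<s_j/10,\ s_j/100<|z-(c_j,0)|<s_j/10,\ y\ge0\}$. Moreover $|c_j-c_N|\le C\delta_0s_j$ and
\be\label{drift}
|c_{j+1}-c_j|\le C\sqrt{E_j},\qquad |c_j|\le C_j\eps+C\sqrt{E_j},
\ee
the last bound for $\eps$ small depending on $j$.
\end{lem}
\begin{proof}
Apply Lemma \ref{step} successively, at scale $s_j$ and with center $(a,c_{j-1},0)$, starting from $c_{-1}=0$. For \eqref{drift}, compare \eqref{shell} on $S_j\cap S_{j+1}$, and compare \eqref{shell} with Lemma \ref{away} on $S_j$.
\end{proof}

\subsection{Caccioppoli inequality}

\begin{thm}\label{caccthm}
If $G\in\M(B_{200})$, then $\displaystyle\int_{Z_1}\ex(G)\le C\|G-\bU\|^2_{L^2(B_{200}^+)}$.
\end{thm}
\begin{proof}
Let $\eps=\|G-\bU\|_{L^2(B_{100}^+)}$ and $E=\int_{Z_4}\ex(G)$. We first prove that, for every $\sigma>0$,
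\be\label{pre}
\int_{Z_1}\ex(G)\le\sigma E+C_\sigma\eps^2.
\ee
By Lemma \ref{rough} we may assume that $\eps$ is as small as we wish. Covering a tube around $L$ by balls, the same lemma gives $E\le C\tau+C_\tau\eps^2$. So $E$ is also as small as we wish, and we may assume $E>0$.

\smallskip
{\it Step 1 - Two good points.} By the maximal inequality there are $a_\pm\in\pm(2,3)$ at which $E_j\le Cs_jE$ for all $j$. So Lemma \ref{descent} applies at both points, with $s_N$ comparable to $E$. Let $c_\pm$ be the two values of $c_N$, and let $r_\pm=|z-(c_\pm,0)|$. The shells $S_j$ cover the cones
\[
\mathcal C_\pm=\{|x_1-a_\pm|\le r_\pm,\ s_N\le r_\pm\le1/20\}.
\]
By \eqref{drift}, $|c_j-c_\pm|\le C\sqrt{s_jE}$. Therefore \eqref{shell} gives
\be\label{cone}
\Omega(G)=\{t>c_\pm\},\qquad|G-\bU^{c_\pm}|+r_\pm|\nabla(G-\bU^{c_\pm})|\le C\sqrt E\quad\text{in }\mathcal C_\pm.
\ee
Fix a small dyadic number $\tau$. If $\eps$ is small depending on $\tau$, then $s_N\le\tau$ and
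\be\label{cpm}
|c_\pm|\le C_\tau\eps+C\sqrt{\tau E}\le\tau/4.
\ee

{\it Step 2 - Cut and paste.} Let $\psi_\pm$ be cutoffs between the balls of radii $1/4$ and $1/2$ centered at $(a_\pm,0,0)$, and set
\[
V=\bU(t-c_+\psi_+-c_-\psi_-,\ y).
\]
By a change of variables, $\J(V)-\J(\bU)$ is a smooth function of $(c_+,c_-)$. It is nonnegative and vanishes at the origin, so it is at most $C(c_+^2+c_-^2)$.

Take a smooth $\vartheta\colon\R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. With $d_\pm=\frac1{10}\max(r_\pm,s_N)$, define
\[
\eta=\vartheta\Big(\frac{a_+-x_1}{d_+}\Big)\,\vartheta\Big(\frac{x_1-a_-}{d_-}\Big)\,\vartheta(5-2r).
\]
Let $\Psi=G-V$, $G'=V+\eta\Psi$ and $G''=G-\eta\Psi$. Then $G''$ is a competitor for $G$, while $G'$ is a compact perturbation of $\bU$ with $\ex(G')=\ex(G)$ in $Z_1$. Pointwise,
\[
Q(\nabla G')+Q(\nabla G'')-Q(\nabla G)-Q(\nabla V)=-2Q\big(\nabla(\eta\Psi),\nabla((1-\eta)\Psi)\big).
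\]
Let $\Sigma=\{0<\eta<1\}$. By \eqref{cone} and Lemma \ref{away}, $\Omega(G)$ and $\Omega(V)$ agree in $\Sigma\cap\{r_\pm\ge s_N\}$. So $\chi_{\Omega(G')}+\chi_{\Omega(G'')}\le\chi_{\Omega(G)}+\chi_{\Omega(V)}$ outside a set of area $Cs_N^2$. Since $\J(G)\le\J(G'')$, we obtain
\be\label{cost}
\J(G')-\J(V)\le Cs_N^2+C\int_\Sigma|\nabla\Psi|^2+|\nabla\eta|^2|\Psi|^2.
\ee

{\it Step 3 - The cost.} We split $\Sigma$ into three parts.

The part where $r_\pm\le s_N$ lies in two balls of radius $Cs_N$, in which $G$ and $V$ have zeros. There $|\Psi|^2\le Cs_N$, and by Definition \ref{class} the contribution to the integral is at most $Cs_N^2\le CE^2$.

Where $s_N\le r_\pm\le\tau$, the integrand is at most $CEr_\pm^{-2}$ by \eqref{cone}. This part lies in the cones $\mathcal C_\pm$, so it contributes at most $C\tau E$.

In the remaining part we write $\Psi=(G-\bU)+(\bU-V)$. The first term contributes at most $C_\tau\eps^2$. For the second, the integrand is at most $C(c_+^2+c_-^2)r^{-3}$, and the contribution is at most $C(c_+^2+c_-^2)|\log\tau|$.

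Combining Proposition \ref{strict}, \eqref{cost} and \eqref{cpm}, we find
\[
\int_{Z_1}\ex(G)\le C\big(\J(G')-\J(\bU)\big)\le C\big(E+\tau|\log\tau|\big)E+C_\tau\eps^2.
\]
This proves \eqref{pre}.

\smallskip
{\it Step 4 - Absorption.} Let $Z_s(a)=Z_s+(a,0,0)$. We cover $Z_4\cap\{r<1/2\}$ by a fixed number of cylinders $Z_{1/2}(a')$, and we use Lemma \ref{rough} on the rest of $Z_4$. For a suitable $\sigma$, the rescaled form of \eqref{pre} becomes
\[
\int_{Z_s(a)}\ex(G)\le\frac18\sup_{|a'-a|\le4s}\int_{Z_{s/2}(a')}\ex(G)+Cs^{-2}\|G-\bU\|^2_{L^2(B_{200}^+)},
\]
for $s\le1$ and $|a|\le8$. We iterate this inequality from $s=1$, $a=0$. The centers stay in $[-8,8]$, the series $\sum8^{-j}4^j$ converges, and the remainder tends to zero by Lemma \ref{rough}.
\end{proof}

\begin{cor}\label{edge}
Let $G\in\M(B_{1000})$, with $\eps\ge\|G-\bU\|_{L^2(B_{1000}^+)}$ small, and let $\ell=C\eps|\log\eps|$. Then $\int_{Z_1}|\nabla v|^2\le C\eps^2$, and in $\overline{Z_1}\cap\{r\ge\ell\}$
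\[
\Omega(G)=\{t>0\},\qquad|G-\bU|+r|\nabla(G-\bU)|\le C\eps\,r^{-1/2}\log(e/r).
\]
\end{cor}
\begin{proof}
By Theorem \ref{caccthm}, $E_j\le C\eps^2$ for all $j$ and all $|a|\le1$. So Lemma \ref{descent} applies with $s_N$ comparable to $\eps$, and $|c_j|\le C(j+1)\eps$. For $\ell\le r\le1/20$ we use \eqref{shell} with $s_j$ comparable to $r$. For larger $r$ we use Lemma \ref{away}.
\end{proof}

\section{The linearized problem}\label{linear}

\subsection{The free boundary condition}
We use inner variations which are rigid to first order along $L$. Let $\mathsf R(w^1,w^2,w^3)=(-w^2,w^1,0)$. Take $\zeta\in C_c^\infty(\R)$ and a cutoff $\chi(r)$ equal to $1$ near $r=0$, and set
\[
Y=\chi(r)\big(-\zeta'(x_1)t,\ \zeta(x_1),\ 0\big).
\]
Define competitors by $G_s(X+sY(X))=(I+s\chi\zeta'\mathsf R)G(X)$. Differentiating at $s=0$, we see that a minimizer satisfies
\be\label{inner}
\int\T(G,G)+\frac\pi4\int_{\Omega(G)}\dv Y=0,
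\ee
where $\T$ is the symmetric bilinear form with
\[
\T(G,G)=Q(\nabla G)\dv Y+2Q\big(\nabla G,\ \nabla(\chi\zeta'\mathsf RG)-\nabla G\,\nabla Y\big).
\]
Near $L$ we have $\nabla Y=\zeta'\mathsf R+O(r)$. By rotation invariance, $Q(p,\mathsf Rp-p\mathsf R)=0$ for all matrices $p$. Hence $|\dv Y|\le Cr$ and
\be\label{Tbound}
|\T(G,G')|\le C\big(r|\nabla G||\nabla G'|+|G||\nabla G'|+|\nabla G||G'|\big).
\ee
For $G=\bU$, \eqref{inner} reads $\int\T(\bU,\bU)=\frac\pi4\int\zeta$.

Fix $\alpha\in(0,1)$ and $\beta=(1-\alpha)/4$.

\begin{defn}\label{lin}
We say that $W$ solves the \emph{linearized problem} at $\bU$ if it solves \eqref{mixed} in $\{y\ge0\}\setminus L$ and:
\begin{enumerate}
\item $|W|+r|\nabla W|\le CR^{1+\alpha+\beta}r^{-1/2-\beta}$ in $Z_R$, for all $R\ge1$;
\item the component of $\tilde W$ orthogonal to $\bb$ has Dirichlet energy at most $CR^{2+2\alpha}$ in $Z_R$, for all $R\ge1$;
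\item $\int\T(\bU,W)=0$ for all $\zeta$ and $\chi$.
\end{enumerate}
\end{defn}

\begin{lem}\label{limit}
Let $G_k\in\M(B_{R_k})$, with $R_k\to\infty$ and $\lambda_k\to\lambda$. Let $\bU_k=\bU_{\bb_k}$ with $\bb_k\to\bb$, $|\bb_k|=1$, and let $\eps_k\to0$. Assume that, for every $R\ge1$ and all large $k$,
\[
\|G_k-\bU_k\|_{L^2(B_R^+)}\le C\eps_kR^{2+\alpha}.
\]
Then a subsequence of $W_k=(G_k-\bU_k)/\eps_k$ converges in $L^2_{\rm loc}(\{y\ge0\})$ to a solution of the linearized problem.
\end{lem}
\begin{proof}
Apply Corollary \ref{edge} at scale $R$. Outside a tube $\{r<\ell_k\}$, with $\ell_k=C_R\eps_k|\log\eps_k|$, the function $W_k$ solves \eqref{mixed} and satisfies (1). It also satisfies (2). Inside the tube, $|G_k|+|\bU_k|\le C\ell_k^{1/2}$, so there $\int|W_k|^2\le C\ell_k^3/\eps_k^2\to0$. This gives the convergence, together with \eqref{mixed}, (1) and (2).

For (3), subtract \eqref{inner} for $G_k$ and for $\bU_k$. In the tube, both functions have Dirichlet energy at most $C\ell_k$. By \eqref{Tbound}, the tube contributes $O(\ell_k^2)=o(\eps_k)$, and so do the measure terms. Therefore
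\[
\int_{r>\ell_k}2\T(\bU_k,W_k)+\eps_k\T(W_k,W_k)=o(1).
\]
The first integrand is dominated by $Cr^{-1-\beta}$. The second integral is $O(\eps_k\ell_k^{-2\beta})$, which tends to zero.
\end{proof}

The derivatives at $\bU$ of curves of flat solutions are the functions
\be\label{tangent}
W=-(\varphi_0+\varphi_1x_1)\,\p_t\bU+\varphi_1\mathsf R\bU+\bU_\bd,\qquad\varphi_0,\varphi_1\in\R,\quad\bd\cdot\bb=0.
\ee
By Proposition \ref{strict} and Lemma \ref{limit}, they solve the linearized problem.

\subsection{A Liouville theorem}
We recall a standard consequence of separation of variables, see \cite{KMR}. Let $f$ be smooth in the closed upper half disc minus the origin, with $f=0$ on $\{t<0,y=0\}$ and $f_y=0$ on $\{t>0,y=0\}$. Suppose that $|f|\le r^{\gamma_1}$ and $|\Delta f|+r|\nabla\Delta f|\le r^{\gamma_2-2}$, where $\gamma_1<\gamma_2$ are not in $\frac12+\mathbb Z$. Then
\be\label{kon}
f=\sum_{\gamma_1<j+1/2<\gamma_2}f_j\,\mathrm{Re}\,(t+iy)^{j+1/2}+O(r^{\gamma_2}).
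\ee
The coefficients are bounded and linear in $f$, and the remainder can be differentiated twice. We apply this to the components of $\tilde W$. Indeed, $\mathcal LW=0$ expresses $\Delta_z\tilde W$ through $\p_1^2W$ and $\p_1\p_tW$.

\begin{lem}\label{expansion}
Suppose that $W$ and all its $x_1$-derivatives solve the linearized problem. Then there are smooth functions $\varphi(x_1)$ and $\bd(x_1)$, of polynomial growth, such that near $L$
\be\label{exp}
W=-\varphi\,\p_t\bU+\varphi'\,\mathsf R\bU+\bU_{\bd}+O(r^{3/2-\beta}),\qquad\bb\cdot\bd\equiv0.
\ee
\end{lem}
\begin{proof}
We have $\Delta_z\tilde W=O(r^{-3/2-\beta})$. By \eqref{kon}, $\tilde W=\mathbf a(x_1)U_t+O(r^{1/2-\beta})$, and this expansion can be differentiated in $x_1$. Since $\nabla U_t\notin L^2$, property (2) forces $\mathbf a=-\varphi\bb$ for a scalar function $\varphi$.

The function $-\varphi\,\p_t\bU+\varphi'\mathsf R\bU$ satisfies the boundary conditions in \eqref{mixed}. It is annihilated by $\mathcal L$ when $\varphi$ is affine. In general, $\mathcal L$ maps it to terms containing $\varphi''$ or $\varphi'''$, which are $O(r^{-1/2})$. We subtract it from $W$ and apply \eqref{kon} again, with $\gamma_2=3/2-\beta$. This gives the expansion.

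It remains to show that $m=\bb\cdot\bd(0)$ vanishes; other points follow by translation. Let $W_0$ be the function \eqref{tangent} with coefficients $\varphi(0)$, $\varphi'(0)$ and $\bd(0)-m\bb$. The rescalings $\rho^{-1/2}(W-W_0)(\rho X)$ satisfy (3). They converge to $m\bU$ as $\rho\to0$, with bounds $Cr^{-1/2}$ for the functions and $Cr^{-3/2}$ for their gradients. By \eqref{Tbound} and dominated convergence, $0=m\int\T(\bU,\bU)=\frac\pi4m\int\zeta$.
\end{proof}

\begin{prop}\label{liouville}
Every solution of the linearized problem has the form \eqref{tangent}.
\end{prop}
\begin{proof}
Let $\psi(x_1)$ be a Schwartz function with $\hat\psi\in C_c^\infty(\R\setminus\{0\})$. We show that $W^\psi=W*\psi$ vanishes. Lemma \ref{expansion} applies to $W^\psi$; let $\varphi$ and $\bd$ be its coefficients. In this proof a hat denotes the Fourier transform in $x_1$, with variable $\xi$. We set
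\[
\kappa=|\xi|,\qquad\bn=(i\xi,-\kappa,0),\qquad\mu=\frac{\lambda-1}{\lambda+1}\in\Big(-\frac13,\frac13\Big),
\]
and dot products are bilinear.

\smallskip
{\it Step 1 - An explicit solution.} Define a trace $q$, supported in $\{t\ge0\}$, by
\be\label{q}
\hat q=\big(\mathbf a\,t^{-1/2}+c\,\bn\,t^{1/2}\big)e^{-\kappa t},\qquad\mathbf a=-\tfrac12\hat\varphi\,\bk,\qquad c=\frac{2\mu}{\kappa}\,\bn\cdot\mathbf a.
\ee
We claim that $Mq=0$ in $\{t>0\}$. Take the Laplace transform in $t$, with variable $p$, and put $\mathbf p=(i\xi,p,0)$. Then
\[
M=(\kappa^2-p^2)^{-1/2}\big[(\kappa^2-p^2)I-(\lambda-1)\mathbf p\otimes\mathbf p\big],\qquad\mathbf p\cdot\bn=-\kappa(\kappa+p).
\]
The transform of $q$ is $\sqrt\pi\,[\mathbf a(\kappa+p)^{-1/2}+\frac c2\bn(\kappa+p)^{-3/2}]$. So the transform of $Mq$ is $\sqrt\pi(\kappa-p)^{-1/2}$ times
\[
(\kappa-p)\mathbf a+\frac1{\kappa+p}\Big[\frac c2(\kappa-p)\bn-(\lambda-1)\Big(\mathbf p\cdot\mathbf a-\frac{c\kappa}2\Big)\mathbf p\Big].
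\]
At $p=-\kappa$ the bracket equals $[\frac12(\lambda+1)c\kappa-(\lambda-1)\bn\cdot\mathbf a]\bn=0$. The transform of $Mq$ is thus holomorphic in $\{\mathrm{Re}\,p<\kappa\}$, with polynomial growth. This proves the claim, and so $\Ext q$ solves \eqref{mixed}.

\smallskip
{\it Step 2 - Uniqueness.} Let $D=W^\psi-\Ext q$. It is a tempered solution whose spectrum in $x_1$ is a compact subset of $\R\setminus\{0\}$, so it is the extension of its trace. The terms $t^{-1/2}$ cancel in this trace. By \eqref{exp}, the trace is locally in $H^{1/2}$, with polynomial bounds. Therefore $D$ is an $H^1_{\rm loc}$ solution of \eqref{mixed} with polynomial growth, and so are its $x_1$-derivatives. Such solutions satisfy
\[
\int_{B_R^+}|\nabla D|^2\le CR^{-2}\int_{B_{2R}^+}|D|^2 .
\]
Applying this repeatedly, we get $\p_1^jD=0$ for some $j$. In view of its spectrum, $D=0$.

\smallskip
{\it Step 3 - The symbol.} By \eqref{exp}, the coefficient of $t^{1/2}$ in the trace of $W^\psi$ is $\varphi'\mathsf R\bk+(d_1,\lambda^{-1/2}d_2,d_3)$. By \eqref{q}, its transform is $c\bn-\kappa\mathbf a$. We take the product with $M_0\bk=(k_1,\lambda k_2,k_3)$ and use $\bb\cdot\bd=0$. This gives
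\[
\Big[\frac\kappa2-\frac\mu\kappa(i\xi k_1-\kappa k_2)(i\xi k_1-\lambda\kappa k_2)-(\lambda-1)i\xi k_1k_2\Big]\hat\varphi=0.
\]
The imaginary terms cancel, and we are left with
\be\label{symbol}
|\xi|\Big(\frac12+\mu\,(b_1^2-b_2^2)\Big)\hat\varphi=0.
\ee
The factor in parentheses exceeds $1/6$. Hence $\varphi=0$, $q=0$ and $W^\psi=0$.

\smallskip
{\it Step 4 - Conclusion.} As $\psi$ is arbitrary, $W$ is a polynomial in $x_1$. It is affine by (1), since $1+\alpha+\beta<2$. So Lemma \ref{expansion} applies to $W$ itself, with $\varphi$ affine. The function $D=W+\varphi\,\p_t\bU-\varphi'\mathsf R\bU$ solves \eqref{mixed}, is affine in $x_1$, and is $O(r^{1/2})$ near $L$. It is $O(R^{1/2+\alpha})$ on $\{r=R,\ |x_1|\le R\}$. The components of $\p_1\tilde D$ are harmonic functions of $z$, hence series in $\mathrm{Re}\,(t+iy)^{j+1/2}$ with $j\ge0$. They are $O(r^{\alpha-1/2})$ at infinity, so they vanish. The same argument for $\tilde D$ gives $D=\bU_\bd$, and $\bb\cdot\bd=0$ by \eqref{exp}.
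\end{proof}

\section{The improvement of flatness lemma}\label{final}

For $x_0\in F(G)$ we define
\[
H(x_0,\rho)=\inf\big\{\rho^{-2}\|G-\bV\|_{L^2(B_\rho^+(x_0))}\colon\bV\text{ is a flat solution}\big\}.
\]
Two facts will be used. First, if $\bV$ is close to $G$ in this norm, then its front passes close to $x_0$, relative to $\rho$. This follows from $g(x_0)=0$, the H\"older bound and Proposition \ref{nondeg}. Second, consider the flat solutions whose front meets $\overline{\B_{1/2}}$. They are parametrized by the normal, the offset and $\bb$. This parametrization is an injective $C^1$ immersion of a compact set into $L^2(B_1^+)$, so the $L^2$ distance is comparable to the distance of the parameters.

\begin{lem}[Improvement of flatness]\label{impf}
For every $\alpha\in(0,1)$ there are $\eps_0,K>0$ with the following property. If $G\in\M(B_1)$, $0\in F(G)$ and $H(0,1)\le\eps\le\eps_0$, then $H(0,\rho)\le K\eps\rho^\alpha$ for all dyadic $\rho\le1$.
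\end{lem}
\begin{proof}
Suppose that the conclusion fails with $K=k$ for some $G_k$ and some $\eps=\eps_k'\le k^{-2}$. Let $\rho_k$ be the largest dyadic radius at which it fails. Since $\rho^2H(0,\rho)$ is nondecreasing, $\rho_k\to0$ and $\eps_k:=H(0,\rho_k)\le8/k$. After rescaling by $\rho_k$, we have $H(0,1)=\eps_k>0$ and $H(0,R)\le\eps_kR^\alpha$ for all dyadic $R\in[1,1/\rho_k]$.

Choose flat solutions $\bV_R$ which realize these infima up to a factor $2$. By the two facts above,
\[
\|\bV_{2R}-\bV_R\|_{L^2(B_{R'}^+)}\le C\eps_kR^\alpha(R')^2\qquad\text{for }R'\ge R
\]
and $k$ large. Summing over dyadic scales, $\|G_k-\bV_1\|_{L^2(B_R^+)}\le C\eps_kR^{2+\alpha}$. After a rigid motion, $\bV_1=\bU_{\bb_k}$, and the center of the balls is a point $x_k\to0$.

By Lemma \ref{limit} and Proposition \ref{liouville}, a subsequence of $(G_k-\bV_1)/\eps_k$ converges in $L^2(B_2^+)$ to a function of the form \eqref{tangent}. We move the parameters of $\bV_1$ by $\eps_k$ in the corresponding direction. This produces flat solutions at distance $o(\eps_k)$ from $G_k$ in $L^2(B_1^+(x_k))$, contradicting $H(x_k,1)=\eps_k$.
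\end{proof}

\begin{cor}\label{reg}
There is $\eps_1>0$ such that, if $G\in\M(B_1)$, $0\in F(G)$ and $H(0,1)\le\eps_1$, then $0$ is a regular point of $F(G)$.
\end{cor}
\begin{proof}
At all $x_0\in F(G)\cap\B_{1/2}$ we have $H(x_0,1/2)\le4\eps_1$. We apply Lemma \ref{impf} at these points with $\alpha=1/2$. The normals of the approximating flat solutions converge, at rate $C\eps_1\rho^\alpha$, to a vector $n(x_0)$. All the vectors $n(x_0)$ are within $C\eps_1$ of a fixed one. By Corollary \ref{edge}, in $\B_{c\rho}(x_0)$ the set $\Omega(G)$ agrees with the approximating half plane outside a strip of width $C\rho^{1+\alpha'}$, for any $\alpha'<\alpha$. This strip contains $x_0$. Hence, near $x_0$,
\[
\{(x-x_0)\cdot n(x_0)>C|x-x_0|^{1+\alpha'}\}\subset\Omega(G)\subset\{(x-x_0)\cdot n(x_0)>-C|x-x_0|^{1+\alpha'}\}.
\]
It follows that, near $0$, $\Omega(G)$ is the region above a $C^{1,\alpha'}$ graph. Since $H(x_0,\rho)\to0$ at each point of this graph, we can repeat the argument there with any $\alpha<1$.
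\end{proof}

By Propositions \ref{red} and \ref{opt}, the jump $[w]$ is locally $C^{0,1/2}$. The other assertions of our theorems follow from one compactness argument. Suppose that one of them fails along a sequence of minimizers $w_k$, with singular points $x_k$. We use Proposition \ref{red} at $x_k$ and rescale. For Theorem \ref{flat} and Theorem \ref{main}(2) the scale is fixed. For Theorem \ref{main}(1) it is chosen so small that the bound in Definition \ref{class} does not depend on $k$. This gives $G_k\in\M(B_1)$ for which $0$ is a singular point. By Lemma \ref{compact}, a subsequence converges to a minimizer $G$ with $0\in F(G)$. It suffices to show that some blow-up of $G$ at $0$ is a flat solution. In that case Corollary \ref{reg} applies to a fixed rescaling of $G_k$ for $k$ large, which is a contradiction.

\begin{proof}[Proof of Theorem \ref{flat}]
Here $\bar\eps=\bar\eps_k\to0$, so $G$ is an $H^1$ solution of \eqref{mixed}. By difference quotients, all its $x_1$-derivatives are $H^1_{\rm loc}$ solutions. In particular, the $H^1$ norms of these derivatives on the slices $\{x_1=a\}$ are locally bounded. Poincar\'e's inequality and estimates on dyadic shells then give $|\p_1^jG|+r|\nabla\p_1^jG|\le C_j$. By \eqref{kon}, $G=\bU_{\bd(x_1)}+O(r^{3/4})$ with $\bd$ smooth. The blow-up of $G$ at $0$ is thus $\bU_{\bd(0)}$. By Lemma \ref{compact} it is a nonzero minimizer, and by Remark \ref{norm} it is flat.
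\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the following known fact \cite[Proposition 4.5 and Corollary 4.6]{DT}, which rests on \cite{DS}. If the thin space is a plane, every blow-up at a free boundary point of an even local minimizer of $\int|\nabla G|^2+\mathcal L_2(\Omega(G))$, with any number of components, is a constant vector times a rotation of $U$.

In case 1 we have $\nu_k\to0$, so $G$ minimizes $\J$ with $\lambda=1$. Then $Q(\nabla G)$ differs from $|\nabla G|^2$ by a null Lagrangian, and the fact applies to a multiple of the even reflection of $G$.

In case 2 we have $g^1=g^2=0$. Then $(G^1,G^2)$ is a solution with zero trace, so it is $O(y)$ and disappears in the blow-up. The function $G^3$ is a local minimizer of the scalar functional, and the fact applies to it.

In both cases the blow-up is, after a rotation, a nonzero minimizer of the form $\bU_\bd$. It is flat by Remark \ref{norm}.
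\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W.~K. Allard. On the first variation of a varifold. {\em Ann. of Math.}, 95:417--491, 1972.

\bibitem{BIL} J.-F. Babadjian, F.~Iurlano, and A.~Lemenant. Partial regularity for the crack set minimizing the two-dimensional Griffith energy. arXiv:1905.10298.

\bibitem{BS} H.~P. Boas and E.~J. Straube. Integral inequalities of Hardy and Poincar\'e type. {\em Proc. Amer. Math. Soc.}, 103:172--176, 1988.

\bibitem{CEF} X.~Cabr\'e, I.~U. Erneta, and J.-C. Felipe-Navarro. A Weierstrass extremal field theory for the fractional Laplacian. {\em Adv. Calc. Var.}, 17, 2024.

\bibitem{CCF} L.~Caffarelli, F.~Cagnetti, and A.~Figalli. Optimal regularity and structure of the free boundary for minimizers in cohesive zone models. arXiv:1712.08133.

\bibitem{CRS} L.~Caffarelli, J.-M. Roquejoffre, and Y.~Sire. Variational problems with free boundaries for the fractional Laplacian. {\em J. Eur. Math. Soc.}, 12:1151--1179, 2010.

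\bibitem{DHN} G.~De Philippis, J.~Hirsch, and M.~Nahon. Optimal regularity for vectorial, higher order and non-minimizing Bernoulli problems. arXiv:2609.12180.

\bibitem{DR} D.~De Silva and J.-M. Roquejoffre. Regularity in a one-phase free boundary problem for the fractional Laplacian. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 29:335--367, 2012.

\bibitem{DS} D.~De Silva and O.~Savin. Regularity of Lipschitz free boundaries for the thin one-phase problem. {\em J. Eur. Math. Soc.}, 17:1293--1326, 2015.

\bibitem{DT} D.~De Silva and G.~Tortone. A vectorial problem with thin free boundary. arXiv:2010.05782.

\bibitem{ESSPL} S.~Egorov, A.~Sanner, J.~Sulem, L.~Pastewka, and M.~Lebihain. Bridging perturbation and variational approaches in brittle fracture. arXiv:2605.12631.

\bibitem{FM} G.~A. Francfort and J.-J. Marigo. Revisiting brittle fracture as an energy minimization problem. {\em J. Mech. Phys. Solids}, 46:1319--1342, 1998.

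\bibitem{FLS} M.~Friedrich, C.~Labourie, and K.~Stinson. An epsilon-regularity result for Griffith almost-minimizers in the plane. arXiv:2310.07670.

\bibitem{GR} H.~Gao and J.~R. Rice. Shear stress intensity factors for a planar crack with slightly curved front. {\em J. Appl. Mech.}, 53:774--778, 1986.

\bibitem{KMR} V.~A. Kozlov, V.~G. Maz'ya, and J.~Rossmann. {\em Elliptic boundary value problems in domains with point singularities}. Amer. Math. Soc., 1997.

\bibitem{LL} C.~Labourie and A.~Lemenant. Epsilon-regularity for Griffith almost-minimizers in any dimension under a separating condition. arXiv:2211.16180.

\bibitem{LLN} C.~Labourie, A.~Lemenant, and M.~Nahon. Regularity of planar Griffith minimizers with connected cracks through a monotonicity formula. arXiv:2611.09562.

\bibitem{Rice} J.~R. Rice. First-order variation in elastic fields due to variation in location of a planar crack front. {\em J. Appl. Mech.}, 52:571--579, 1985.

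\bibitem{RW} X.~Ros-Oton and M.~Weidner. Improvement of flatness for nonlocal free boundary problems. Preprint, 2024.

\bibitem{RS} A.~R\"uland and W.~Shi. Higher regularity for the Signorini problem for the homogeneous, isotropic Lam\'e system. arXiv:2101.00439.

\bibitem{Si} L.~Simon. Schauder estimates by scaling. {\em Calc. Var. Partial Differential Equations}, 5:391--407, 1997.

\end{thebibliography}
\end{document}
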